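\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Soliton resolution near the ground state]{Soliton resolution near the ground state for the energy-critical NLS in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

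\begin{abstract}
We study the focusing energy-critical Schr\"odinger equation on $\RR^5$ in the energy space, with no assumption of symmetry or decay. We prove that a solution which stays close to the ground states up to its maximal time, finite or infinite, is asymptotically the sum of one modulated travelling ground state and a free wave. The error tends to zero in the energy norm, continuously in time. As a consequence, soliton resolution holds for all solutions whose energy and kinetic energy are at most slightly above those of the ground state.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{CP}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{4/3}u,\qquad u(0)=u_0\in\hdot(\RR^5).
\end{equation}
By \cite{CW}, it has a maximal solution $u\in C((-T_-,T_+);\hdot)$, whose gradient lies in the Strichartz spaces on compact intervals. The energy
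\[E(u)=\frac12\int|\nabla u|^2-\frac3{10}\int|u|^{10/3}\]
is conserved. Let $S(I)=L^{14/3}(I\times\RR^5)$. If $\|u\|_{S(0,T_+)}<\infty$, then $T_+=\infty$ and $u$ scatters. The ground state and its orbit are
\[
W=\Big(1+\frac{|x|^2}{15}\Big)^{-3/2},\qquad
\WW=\Big\{\frac{e^{i\theta}}{\lambda^{3/2}}W\Big(\frac{\cdot-z}{\lambda}\Big):\ \theta\in\RR,\ \lambda>0,\ z\in\RR^5\Big\}.
\]
Since $W\in L^2(\RR^5)$, the travelling waves $e^{i(b\cdot x-|b|^2t)}W(x-2bt)$ also have finite energy.

Much is known when $E(u)\le E(W)$. Below this level, and for $\|\nabla u_0\|_2<\|\nabla W\|_2$, scattering is due to Kenig and Merle \cite{KM} for radial data. The symmetry was removed in \cite{KV}, \cite{Do} and \cite{SZ2,CH} in dimensions $\ge5$, $4$ and $3$. Duyckaerts and Merle \cite{DM} classified the radial solutions with $E(u)=E(W)$, assuming finite mass when the kinetic energy is above that of $W$; see \cite{SZ1,ChW,MMYZZ} for extensions. At that level, a solution which stays near $\WW$ converges exponentially to a fixed element of $\WW$.

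Above the threshold this rigidity is lost. In dimension three, Nakanishi and Roy \cite{NR} proved that a radial $H^1$ solution with energy slightly above $E(W)$ scatters, blows up, or remains near $\WW$. They left the dynamics in the last case open. It includes solutions whose scale tends to $0$ or $\infty$, in infinite time \cite{OP} or, for concentration, in finite time \cite{Sch,Kim}. The soliton resolution conjecture predicts that all solutions near $\WW$ consist asymptotically of one soliton and of radiation. Our main result proves this in dimension five, without symmetry.

\begin{theo}\label{th.main}
There exists $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let $u$ be a solution of \eqref{CP}, with $T_+\in(0,\infty]$, such that
\begin{equation}\label{trapped}
\dist_{\hdot}(u(t),\WW)\le\delta\quad\text{for }0\le t<T_+.
\end{equation}
Then there exist $v_+\in\hdot$ and $C^1$ functions $\theta,\lambda,z,\beta$, with $|\beta|\lesssim\delta$, such that
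\[
Q(t,x)=\frac{e^{i(\theta(t)+\beta(t)\cdot y)}}{\lambda(t)^{3/2}}W(y),\qquad y=\frac{x-z(t)}{\lambda(t)},
\]
satisfies
\begin{equation}\label{resolution}
\lim_{t\to T_+}\big\|u(t)-Q(t)-e^{it\Delta}v_+\big\|_{\hdot}=0.
\end{equation}
Moreover $\|u-Q\|_{S(0,T_+)}<\infty$, $\lambda'\in L^2(0,T_+)$, and $|\beta(t)|$ has a limit. Finally, $\lambda(t)=o(\sqrt t)$ if $T_+=\infty$, and $\lambda(t)=o(\sqrt{T_+-t})$ if $T_+<\infty$.
\end{theo}

Together with the threshold theory, this gives a statement in which closeness to $\WW$ is not assumed.

\begin{theo}\label{th.above}
There exists $\delta_1>0$ such that any solution of \eqref{CP} with
\[
E(u)\le E(W)+\delta_1,\qquad \limsup_{t\to T_+}\|\nabla u(t)\|_2^2\le\|\nabla W\|_2^2+\delta_1
\]
either scatters forward in time or satisfies \eqref{resolution}.
\end{theo}

\begin{remark}
If $T_+<\infty$, the free wave in \eqref{resolution} can be replaced by the fixed function $e^{iT_+\Delta}v_+$. Thus the ground state, up to a small boost, is the universal profile of small type II blow-up. For the wave equation, the corresponding theorem is due to Duyckaerts, Kenig and Merle \cite{DKM1,DKM2}. Their channels of energy rely on finite speed of propagation and are not available here.
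\end{remark}

\begin{remark}
The parameter $\beta$ cannot be omitted, since slow travelling waves satisfy \eqref{trapped}. We do not claim that $\lambda$ converges when $T_+=\infty$, nor that $\beta\to0$ when $T_+<\infty$, and we do not construct blow-up solutions. Other dimensions, and solutions far above the threshold, are not treated.
\end{remark}

The usual proofs of asymptotic stability in a critical space (see Beceanu \cite{Be}) project on the continuous spectrum of the linearized operator and obtain integrable modulation rates. This is not possible here. The zero modes lie in the continuous spectrum, and $W\notin\dot H^{-1}$. Moreover $xW\notin L^2$, so that $b\mapsto e^{ib\cdot x}W$ is not differentiable in $\hdot$ at $b\ne0$. We only prove that the modulation rates are square integrable, and the proof rests on three observations.

First, the nonlinear terms can be controlled by the a priori energy bound together with one norm of $u-Q$ which has no derivative and is Galilean invariant. Second, the wave emitted by an accelerating soliton is not bounded in this norm by the $L^2$ norm of the acceleration, but it saturates when the soliton leaves its tail behind. The resulting sublinear bound, with exponent $3/4$, is exactly compensated by the power $4/3$ in $F$. Third, a travelling soliton cannot change its scale quickly, because its mass lies away from the zero frequency. This is what closes a double Duhamel argument, in the spirit of \cite{Ta,KV}, for the convergence in $\hdot$.

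Section \ref{sec.mod} sets up the modulation. In Section \ref{sec.wave} we estimate the wave that it generates, and in Section \ref{sec.lin} we study the linearized equation. Section \ref{sec.est} contains the global space-time estimate. The two theorems are proved in Section \ref{sec.proof}. The spectral lemma and two routine lemmas are proved in the appendix.

\section{Modulation of solutions close to $W$}\label{sec.mod}

We write $\|\cdot\|_r$ for the $L^r(\RR^5)$ norm, $\la f,g\ra=\re\int f\bar g$, $\la f,g\ra_1=\la\nabla f,\nabla g\ra$ and $\la y\ra=(1+|y|^2)^{1/2}$. Let
\[
\Lambda=\tfrac32+y\cdot\nabla,\qquad V=W^{4/3},\qquad \VV f=F'(W)f=\tfrac73V\re f+iV\im f.
\]
Strichartz estimates are used including the endpoint $L^2_tL^{10/3}_x$, whose dual is $L^2_tL^{10/7}_x$ \cite{KT}.

\subsection{Moving frames}
For parameters $(\theta,\lambda,z,b)$, put $\beta=\lambda b$, $y=(x-z)/\lambda$ and
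\[\Gamma f(x)=\lambda^{-3/2}e^{i(\theta+\beta\cdot y)}f(y).\]
When the parameters depend on $t$, define $s$ by $ds=\lambda^{-2}dt$, $s(0)=0$. The modulation rates $m=(\omega,\mu,\xi,\zeta)\in\RR^{12}$ are
\[
\omega=\lambda^2(\theta'-b\cdot z'+|b|^2),\qquad \mu=\lambda\lambda',\qquad \xi=\lambda(z'-2b),\qquad \zeta=\lambda^3b'.
\]
With $m\cdot\ZZ f=\omega f+i\mu\Lambda f+i\xi\cdot\nabla f+\zeta\cdot yf$, a direct computation gives
\begin{equation}\label{frame}
(i\partial_t+\Delta)(\Gamma U)=\lambda^{-2}\,\Gamma\big(i\partial_sU+\Delta U-m\cdot\ZZ U\big).
\end{equation}
Let $\Gamma^{t'}(t)$ be the frame with $m\equiv0$ that coincides with $\Gamma$ at time $t'$. We call it the \emph{free continuation}. Then $\Gamma^{t'}(t)W$ is an exact solution of \eqref{CP}, and
\begin{equation}\label{galilei}
e^{i(t-t')\Delta}\Gamma(t')=\Gamma^{t'}(t)\,e^{i(t-t')\Delta/\lambda(t')^2}.
\end{equation}

Local norms are measured in the real Hilbert space $\HH$ defined by
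\[\|f\|_\HH^2=\int\la y\ra^{-16/3}\big(|f|^2+|\nabla f|^2\big)dy.\]
Note that $\la y\ra^{1/8}\in\HH$. For $|\beta|\le1$, the H\"older and Sobolev inequalities give
\begin{equation}\label{local}
\begin{aligned}
\|f\|_\HH&\lesssim\|\nabla(e^{i\beta\cdot y}f)\|_r&&(2\le r\le4),\\
\|\nabla(e^{i\beta\cdot y}\VV f)\|_r&\lesssim\|f\|_\HH&&(4/3\le r\le2),
\end{aligned}
\end{equation}
the first one for functions vanishing at infinity in the Sobolev sense.

\subsection{Decomposition of the solution}
Let $Z=\ZZ W=(W,i\Lambda W,i\nabla W,yW)$. Fix $Y_j\in C_c^\infty$, with the same parity as $Z_j$ under $y\mapsto-y$, such that $\la iZ_k,Y_j\ra=\delta_{jk}$. Define
\[m^0_j(f)=\la i(\Delta f+\VV f),Y_j\ra+\la f,Y_j\ra.\]
From now on $u$ satisfies \eqref{trapped}, with $\delta_0$ small. The next two lemmas are proved in Subsection \ref{app.mod}.

\begin{lemma}\label{lem.mod}
There exist $C^1$ parameters on $[0,T_+)$ such that, with $Q=\Gamma W$ and $\eta=u-Q=\Gamma\eps$, we have $\la\eps,Y_j\ra=0$ for all $j$ and
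\[
|\beta|+\|\eta\|_{\hdot}+\|\eps\|_\HH\lesssim\delta,\qquad |m-m^0(\eps)|\lesssim\delta\|\eps\|_\HH.
\]
In particular $|m|\lesssim\|\eps\|_\HH\lesssim\delta$.
\end{lemma}

By \eqref{frame},
\begin{equation}\label{eq.eta}
\partial_t\eta=i\Delta\eta+iD-iG,\qquad \partial_tQ=i\Delta Q+iF(Q)+iG,
\end{equation}
where
\[G=\lambda^{-2}\Gamma(m\cdot Z),\qquad D=F(u)-F(Q)=\lambda^{-2}\Gamma\VV\eps+\NN,\]
the last equality being the definition of $\NN$. Our goal is to bound, in $L^2(dt)$, the function
\[k(t)=\lambda^{-1}\|\eps\|_\HH+\|\eta\|_{20/3}^{4/3}.\]

\begin{lemma}\label{lem.N}
We have $\|\nabla\NN\|_{10/7}\lesssim\delta^{1/6}k$ and $\|\nabla D\|_{10/7}+|m|/\lambda\lesssim k$.
\end{lemma}

\section{The wave generated by the modulation}\label{sec.wave}

Extend the frame to $t<0$ by free continuation. Write $W=\sum W_R$, $R=1,2,4,\dots$, using a smooth radial dyadic partition of unity, and let $Z_R=\ZZ W_R$. Define
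\[
\Psi_R(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}\big[\lambda^{-2}\Gamma(m\cdot Z_R)\big](t')\,dt',\qquad \Psi=\sum_R\Psi_R,
\]
so that $\Psi$ is the Duhamel term of $-iG$. Let
\[M(t)=\sup_{T>0}\frac1T\int_{t-T}^t\frac{|m|}{\lambda}\,dt',\]
and define $M_\zeta\le M$ in the same way with $\zeta$ in place of $m$.

\begin{prop}\label{prop.wave}
Assume $\lambda M\le1$ at time $t$. Then, at this time,
\begin{equation}\label{wave.global}
\|\Psi\|_{20/3}\lesssim M^{3/4}.
\end{equation}
For each dyadic $R_0$, we have $\Gamma^{-1}\sum_{R\ge R_0}\Psi_R=\kappa+h$, where $\kappa$ does not depend on $y$ and
\begin{equation}\label{wave.local}
|\kappa|\lesssim\lambda(MM_\zeta)^{1/2}+R_0^{-1}\lambda M,\qquad
\|h\|_\HH\lesssim\big(R_0^{-1/8}+(\lambda M)^{1/4}\big)\lambda M.
\end{equation}
\end{prop}

\begin{proof}
By scaling, assume $\lambda(t)=1$. We may assume $M>0$. A subscript $T$ denotes evaluation at time $t-T$. Let $T_0=1/(2M)$. By the definition of $m$, $\lambda_T\le1+TM$ for all $T$, and for $T\le T_0$,
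\begin{equation}\label{drift}
\tfrac12\le\lambda_T\le\tfrac32,\qquad |b_T-b|\lesssim TM,\qquad |z-z_T-2Tb_T|\lesssim(T+T^2)M.
\end{equation}
Let $\Psi_R[T_1,T_2]$ be the part of $\Psi_R$ with $T_1\le t-t'\le T_2$. By \eqref{frame} it has two expressions:
\begin{align}
\Psi_R[T_1,T_2]&=-i\int_{T_1}^{T_2}e^{iT\Delta}\lambda_T^{-2}\,\Gamma_T(m_T\cdot Z_R)\,dT\label{form1}\\
&=\Big[e^{iT\Delta}\Gamma_TW_R\Big]_{T_1}^{T_2}-i\int_{T_1}^{T_2}e^{iT\Delta}\lambda_T^{-2}\,\Gamma_T\Delta W_R\,dT.\label{form2}
\end{align}
The boundary term vanishes at $T_2=\infty$. If $\varphi$ is supported in $|y|\lesssim R$ and $|\partial^\alpha\varphi|\lesssim R^{-|\alpha|}$, then \eqref{galilei} and the dispersive estimate give, for $2\le r\le\infty$,
\begin{equation}\label{disp}
\|e^{iT\Delta}\Gamma_T\varphi\|_r\lesssim\lambda_T^{-3/2}(R\lambda_T)^{5/r}\Big(1+\frac{T}{(R\lambda_T)^2}\Big)^{-\frac52+\frac5r}.
\end{equation}
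In this sense, $W_R$, $\Lambda W_R$, $\nabla W_R$ have size at most $R^{-3}$, $yW_R$ has size $R^{-2}$, and $\Delta W_R$ has size $R^{-5}$. Applying $\nabla_b=\nabla-ib(t)$ multiplies the bound \eqref{disp} by $(R\lambda_T)^{-1}+|b_T-b|$. We also use that $\int_0^\infty|m_T|\lambda_T^{-1}R^{-2}(1+T/R^2)^{-a}dT\lesssim M$ for $a>1$, and the same with $\zeta$ and $M_\zeta$.

\medskip\noindent\emph{Step 1: recent times.}
Let $\Psi_R^1=\Psi_R[0,T_0]$. Taking the better of \eqref{form1} and \eqref{form2}, we get, for $r\in\{20/3,\infty\}$,
\begin{gather}
\|\Psi^1_R\|_r\lesssim R^{5/r}\min(M,R^{-3}),\label{near1}\\
\|\nabla_b\Psi_R^1\|_\infty\lesssim\min(M,R^{-3})(R^{-1}+R^2M)\lesssim M/R.\label{near2}
\end{gather}
The value at the center $z$ is smaller. The components $\omega,\mu,\xi$ contribute $O(M/R)$ to \eqref{form1}. The function $e^{iT\Delta}(yW_R)$ is odd, so
\begin{equation}\label{odd}
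|e^{iT\Delta}(yW_R)(y)|\lesssim R^{-2}(1+T/R^2)^{-5/2}\min(1,|y|/R).
\end{equation}
By \eqref{galilei} and \eqref{drift}, it is evaluated at a point $|y|\lesssim(T+T^2)M$, where $\min(1,|y|/R)\lesssim(R^3M)^{1/2}(1+T/R^2)$. Hence
\[|\Psi^1_R(z)|\lesssim\min\Big(\frac MR+M_\zeta\min\big(1,(R^3M)^{1/2}\big),\ R^{-3}\Big).\]
Sum over $R\ge R_0$, using $\min(M_\zeta,R^{-3})\le(M_\zeta R^{-3})^{1/2}$ when $R^3M\ge1$. This shows that
\[\kappa:=\sum_{R\ge R_0}(\Gamma^{-1}\Psi_R^1)(0)\]
satisfies the bound in \eqref{wave.local}. By \eqref{near1} and \eqref{near2},
\[|\Gamma^{-1}\Psi^1_R(y)-\Gamma^{-1}\Psi^1_R(0)|\lesssim M(|y|/R)^{1/8}.\]
Together with \eqref{near2}, this shows that recent times contribute $O(R_0^{-1/8}M)$ to $\|h\|_\HH$. By \eqref{near1}, they contribute $O(M^{3/4})$ to \eqref{wave.global}.

\medskip\noindent\emph{Step 2: remote times.}
For $T\ge T_0$, we have $\lambda_T\lesssim TM$ and $|b_T-b|\lesssim1+\lambda_T^{-1}$. We bound the last factor of \eqref{disp} by $(R^2\lambda_T^2/T)^a$, where $0\le a\le\frac52-\frac5r$ is at our disposal.

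For $r=\infty$ use \eqref{form2}, with $a=5/4$ in the boundary term and $a=9/4$ in the integral. Then $\Psi_R[T_0,\infty]$ and its derivative $\nabla_b$ are bounded by
\[
R^{-1/2}T_0^{-5/4}+R^{-1/2}\int_{T_0}^\infty(1+\lambda_T)T^{-9/4}dT\lesssim R^{-1/2}M^{5/4}.
\]
Summing in $R$ completes the proof of \eqref{wave.local}.

For $r=20/3$, let $T_R=\max(T_0,M^{-2}R^{-3})$. If $T_R>T_0$, then \eqref{form1} with $a=7/4$ gives
\[
\|\Psi_R[T_0,T_R]\|_{20/3}\lesssim R^{9/4}\int_{T_0}^{T_R}\Big(\frac{\lambda_T}T\Big)^{7/4}\frac{|m_T|}{\lambda_T}dT\lesssim R^{9/4}M^{11/4}T_R=R^{-3/4}M^{3/4}.
\]
Beyond $T_R$ use \eqref{form2}, with $a=3/4$ in the boundary term and $a=3/2$ in the integral:
\[
\|\Psi_R[T_R,\infty]\|_{20/3}\lesssim R^{-3/4}M^{3/4}+R^{-5/4}\int_{T_R}^\infty\lambda_T^{1/4}T^{-3/2}dT\lesssim R^{-1/2}M^{3/4}.
\]
Summing in $R$ gives \eqref{wave.global}.
\end{proof}

\section{The linearized equation around $W$}\label{sec.lin}

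Let $L_+=-\Delta-\frac73V$ and $L_-=-\Delta-V$. We use the following classical facts (see \cite{Re} and \cite[Section 3]{DM}). On real-valued functions of $\hdot$, the kernel of $L_+$ is spanned by $\Lambda W$ and the $\partial_jW$, and the kernel of $L_-$ by $W$. Moreover $L_-\ge0$, and $L_+\ge0$ on spherical harmonics of degree $\ell\ge1$.

The next lemma excludes embedded eigenvalues and resonances. It is proved in Subsection \ref{app.spec}. Let $V_1=\frac53V$ and $V_2=\frac23V$, so that $\VV f=V_1f+V_2\bar f$.

\begin{lemma}\label{lem.spec}
Let $\tau>0$, and let $a,c\in\HH$ satisfy
\[a=(-\Delta-\tau-i0)^{-1}(V_1a+V_2c),\qquad c=(-\Delta+\tau)^{-1}(V_1c+V_2a).\]
Then $a=c=0$.
\end{lemma}

Define real-linear operators
\[
Bf=i\VV f-i\,m^0(f)\cdot Z,\qquad B_{R_0}f=i\VV f-i\,m^0(f)\cdot\sum_{R<R_0}Z_R,
\]
and, for $T>0$, $\KK(T)=e^{iT\Delta}B$ and $\KK_{R_0}(T)=e^{iT\Delta}B_{R_0}$. Both kernels are set to zero for $T\le0$.

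\begin{prop}\label{prop.lin}
The kernel $\KK$ is integrable with values in the bounded operators on $\HH$, and $\|\KK-\KK_{R_0}\|_{L^1}\lesssim R_0^{-1/8}$. The operator $f\mapsto f-\KK*f$ is invertible on $L^2(\RR;\HH)$ and commutes with $y\mapsto-y$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to time-harmonic solutions.}
By \eqref{local} and the $L^{4/3}\to L^4$ dispersive estimate, $\|\KK_{R_0}(T)\|\lesssim_{R_0}(1+T)^{-5/4}$. By \eqref{disp} and \eqref{odd}, $\int_0^\infty\|e^{iT\Delta}Z_R\|_\HH dT\lesssim R^{-1/8}$. This proves the first assertion. The parity statement follows from the choice of the $Y_j$.

The operator $B_{R_0}$ maps $\HH$ into $\la y\ra^{-4/3}H^1$. Hence $\KK_{R_0}(T)$ is a norm limit, uniformly in $T$, of operators $\chi e^{iT\Delta}\chi B_{R_0}$ with $\chi\in C^\infty_c$. It is therefore compact and norm continuous for $T>0$. Consequently the Fourier transform $\widehat\KK(\tau)$, acting on the complexification of $\HH$, is compact, is continuous in $\tau$, and tends to $0$ at infinity. By the Fredholm alternative and Plancherel's theorem, it suffices to show that any solution of $f=\KK*f$ of the form
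\[f(s)=e^{-i\tau s}f_1+e^{i\tau s}f_2,\qquad \tau\ge0,\quad f_1,f_2\in\HH,\]
vanishes. Such a solution satisfies $\partial_sf=i\Delta f+Bf$, so that $\frac d{ds}\la f,Y_j\ra=-\la f,Y_j\ra$. Thus $\la f,Y_j\ra=0$. It is then enough to show that $f(s)$ lies in the real span of the $iZ_j$. Write $m^0(f)=(\omega,\mu,\xi,\zeta)$.

\medskip\noindent\emph{Step 2: the case $\tau>0$.}
Choose real functions $\alpha_1,\dots,\alpha_4$ of frequency $\tau$ such that $\alpha_1'=\omega$, $\alpha_2'=-\mu$, $\alpha_4'=\zeta$ and $\alpha_3'+2\alpha_4=-\xi$. Then
\[g=\alpha_1iW+\alpha_2\Lambda W+\alpha_3\cdot\nabla W+i\alpha_4\cdot yW\]
solves $\partial_sg=i\Delta g+i\VV g+i\,m^0(f)\cdot Z$. Also $e^{iT\Delta}g(s-T)\to0$ in distributions as $T\to\infty$. Therefore
\[(f+g)(s)=i\int_0^\infty e^{iT\Delta}\,\VV(f+g)(s-T)\,dT.\]
Writing $f+g=e^{-i\tau s}a+e^{i\tau s}\bar c$, we find the system of Lemma \ref{lem.spec}. Hence $f=-g$.

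\medskip\noindent\emph{Step 3: the case $\tau=0$.}
Now
\[L_+\re f=-\omega W-\zeta\cdot yW,\qquad L_-\im f=-\mu\Lambda W-\xi\cdot\nabla W.\]
Test the first equation against $\chi(y/\rho)\partial_jW$, where $\chi$ is a radial cut-off. The left-hand side is $O(\rho^{-6}\int_{|y|\approx\rho}|f|)=O(\rho^{-5/6})$. Since $\la y_jW,\partial_jW\ra\ne0$, we get $\zeta=0$.

It follows that $Bf\in L^2$, and $f=\KK*f$ is the Newton potential of $-iBf$. Thus $f\in L^{10}$. Test the two equations against $\chi(y/\rho)\Lambda W$ and $\chi(y/\rho)W$ respectively. The left-hand sides are $O(\rho^{-1/2})$ and $\la W,\Lambda W\ra=-\|W\|_2^2$, so $\omega=\mu=0$.

As $L_-(y_jW)=-2\partial_jW$, the function $\tilde f=f-\frac i2\xi\cdot yW\in L^{10}$ solves $-\Delta\tilde f=\VV\tilde f$. The right-hand side is in $L^{10/7}$, so $\tilde f\in\hdot$. Hence $\tilde f$ is a combination of $iW$, $\Lambda W$ and $\nabla W$, as required.
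\end{proof}

\section{A global space-time estimate}\label{sec.est}

\begin{prop}\label{prop.est}
If $\delta_0$ is small enough, then $\|k\|_{L^2(0,T_+)}\lesssim\delta$.
\end{prop}

\begin{proof}
Fix $t_1<T_+$, let $s_1=s(t_1)$, and put
\[X=\|\eps\|_{L^2((0,s_1);\HH)},\qquad Y=\|\eta\|^{4/3}_{L^{8/3}((0,t_1);L^{20/3})}.\]
Then $\|k\|_{L^2(0,t_1)}\approx X+Y$. By continuity in $t_1$, it suffices to prove $X+Y\lesssim\delta$ under the assumption $X+Y\le\delta^{1/2}$.

By the maximal theorem, $\|M\|_{L^2(0,t_1)}\lesssim X$. We also have $\lambda M\lesssim\delta^{1/2}$ on $[0,t_1]$. Indeed, averages over $T\le\lambda(t)^2$ are controlled by $|m|\lesssim\delta$, since $|(\lambda^2)'|\lesssim\delta$, and longer averages by the Cauchy--Schwarz inequality. So Proposition \ref{prop.wave} applies.

\medskip\noindent\emph{Step 1: the bound on $Y$.}
The function $\eta-\Psi$ solves the Schr\"odinger equation with source $iD$ and data $\eta(0)$. The pair $(8/3,20/7)$ is admissible and $\dot W^{1,20/7}\subset L^{20/3}$. By Lemma \ref{lem.N} and \eqref{wave.global},
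\[Y\lesssim(\delta+X+Y)^{4/3}+\|M\|_{L^2(0,t_1)}.\]
Hence
\begin{equation}\label{Ybound}
Y\lesssim\delta+X.
\end{equation}

\medskip\noindent\emph{Step 2: an integral equation for $\eps$.}
We will choose a large dyadic $R_0$, then a large $L$, and finally $\delta_0$. Write $\eta=\eta_0+\eta_1+\sum_{R\ge R_0}\Psi_R$, where
\begin{align*}
\eta_0&=e^{it\Delta}\eta(0)+i\int_0^te^{i(t-t')\Delta}\NN\,dt',\\
\eta_1&=\int_0^te^{i(t-t')\Delta}\lambda^{-2}\,\Gamma\Big(i\VV\eps-i\,m\cdot\sum_{R<R_0}Z_R\Big)dt'.
\end{align*}
By \eqref{local}, the endpoint Strichartz estimate, Lemma \ref{lem.N} and \eqref{Ybound},
\begin{equation}\label{eta0}
\|\Gamma^{-1}\eta_0\|_{L^2_s\HH}\lesssim\|\nabla\eta_0\|_{L^2_tL^{10/3}}\lesssim\delta+\delta^{1/6}X.
\end{equation}
If $m$ is replaced by $m^0(\eps)$, then $\Gamma^{-1}\eta_1$ becomes $\int_0^s\KK(s,s')\eps(s')ds'$, with
\[
\KK(s,s')=\Gamma(t)^{-1}e^{i(t-t')\Delta}\Gamma(t')B_{R_0}=\Gamma(t)^{-1}\Gamma^{t'}(t)\,\KK_{R_0}\Big(\frac{t-t'}{\lambda(t')^2}\Big).
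\]
Applying \eqref{local} with $r=2$, and then with $r=4$ and $r=4/3$, we get
\[\|\KK(s,s')\|\lesssim_{R_0}\min\Big(1,\Big(\frac{\lambda(t)\lambda(t')}{t-t'}\Big)^{5/4}\Big).\]

Assume $\delta L\ll1$. If $s-s'\ge L$, then $t-t'\gtrsim L\max(\lambda(t),\lambda(t'))^2$. Under the isometry $f\mapsto f/\lambda$ from $L^2(ds)$ to $L^2(dt)$, this part of the kernel is bounded by a constant times
\[(\lambda(t)\lambda(t'))^{1/4}(t-t')^{-5/4}\lesssim\min(\lambda(t),\lambda(t'))^{1/4}(t-t')^{-9/8}.\]
By Schur's test, it defines an operator of norm $O_{R_0}(L^{-1/8})$ on $L^2_s\HH$. The same bound holds for the part $T\ge L$ of the convolution with $\KK_{R_0}$.

If $0<s-s'\le L$, then $|m|\lesssim\delta$ implies that the parameters of the symmetry $\Gamma(t)^{-1}\Gamma^{t'}(t)$ are within $O_L(\delta)$ of those of the identity. Also $(t-t')/\lambda(t')^2=s-s'+O_L(\delta)$. These symmetries act on $\HH$ in a strongly continuous way, and $\KK_{R_0}(T)$ is compact and norm continuous for $T>0$. Hence $\|\KK(s,s')-\KK_{R_0}(s-s')\|$ tends to $0$ with $\delta$, uniformly for $s-s'$ in a compact subset of $(0,L]$, and it is bounded. By Young's inequality, the corresponding operator norm tends to $0$ with $\delta$.

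The same kernel bounds show that replacing $m$ by $m^0(\eps)$ costs $O_{R_0,L}(\delta X)$. We conclude that
\begin{equation}\label{eta1}
\|\Gamma^{-1}\eta_1-\KK*\eps\|_{L^2((0,s_1);\HH)}\le\big(CR_0^{-1/8}+C_{R_0}L^{-1/8}+o(1)\big)X,
\end{equation}
where $\eps$ is extended by zero outside $[0,s_1]$, and $o(1)\to0$ as $\delta\to0$ for fixed $R_0$ and $L$. For $s>s_1$, the bound $\|\eps\|_\HH\lesssim\delta$ gives
\begin{equation}\label{end}
\|\KK*\eps\|_{L^2((s_1,\infty);\HH)}\lesssim\sqrt L\,\delta+\|\KK\|_{L^1(L,\infty)}X.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
Let $X_o$ be the $L^2_s\HH$ norm of the odd part of $\eps$. By parity and Lemma \ref{lem.mod}, $\|M_\zeta\|_{L^2(0,t_1)}\lesssim X_o+\delta X$. Fix a small $\vartheta>0$. By \eqref{wave.local}, \eqref{eta0}, \eqref{eta1} and \eqref{end}, we can choose $R_0$, $L$ and $\delta_0$ so that, on $\RR$,
\[\eps-\KK*\eps=h_1+\kappa_1.\]
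Here $\kappa_1$ is independent of $y$, and
\[
\|h_1\|_{L^2_s\HH}\le C_\vartheta\delta+\vartheta X,\qquad \|\kappa_1\|_{L^2_s}\le C(XX_o)^{1/2}+\vartheta X.
\]
The function $\kappa_1$ is even in $y$. Applying Proposition \ref{prop.lin} to the odd part gives $X_o\lesssim C_\vartheta\delta+\vartheta X$. Applying it to the whole equation gives
\[X\lesssim C_\vartheta\delta+\vartheta X+(XX_o)^{1/2}.\]
The implicit constants do not depend on $\vartheta$. For small $\vartheta$ we obtain $X\lesssim\delta$, and \eqref{Ybound} concludes the proof.
\end{proof}

\section{Proof of main results}\label{sec.proof}

Throughout this section, $o(1)$ refers to the limit $t\to T_+$. We write $\tilde f(t)=e^{-it\Delta}f(t)$, $\rho(t)=\|k\|_{L^2(t,T_+)}=o(1)$, and
\[H(I)=i\int_Ie^{-i\sigma\Delta}F(Q(\sigma))\,d\sigma.\]
By Lemma \ref{lem.N} and Strichartz estimates, for $t'\le t$,
\begin{equation}\label{duhamel}
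\tilde u(t)-\tilde u(t')=H([t',t])+O_{\hdot}(\rho(t')).
\end{equation}
We will often use that $\|\nabla F(Q)\|_1\lesssim\lambda^{1/2}$.

\subsection{The radiation term}
By Proposition \ref{prop.est} and interpolation with $L^\infty L^{10/3}$, we have $\eta\in S(0,T_+)$. Also $\lambda'=\mu/\lambda\in L^2(0,T_+)$. If $T_+=\infty$, this gives $\lambda=o(\sqrt t)$. If $T_+<\infty$, then $\lambda$ has a limit. This limit is $0$, since otherwise $\|u\|_{S(0,T_+)}$ would be finite. Hence $\lambda=o(\sqrt{T_+-t})$. In both cases $s\to\infty$ as $t\to T_+$.

For every $\varphi\in H^1$,
\begin{equation}\label{weak}
e^{-it\Delta}\Gamma(t)\varphi\rightharpoonup0\ \text{in }\hdot,\qquad \la\eta(t),\Gamma(t)\varphi\ra_1=o(1).
\end{equation}
By density it suffices to check this for $\varphi\in C_c^\infty$. Tested against a Schwartz function, the first expression is $O(\lambda^{5/2}(1+t)^{-5/2})$. For the second, note that for any test function $\psi$, the function $\la\eps,\psi\ra$ is square integrable and Lipschitz in $s$. Thus $\eps\to0$ in distributions.

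Since $\lambda^{1/2}(1+t)^{-5/2}$ is integrable, \eqref{duhamel} shows that $\tilde u(t)$ has a weak limit $v_+$ in $\hdot$. Define
\[w(t)=u(t)-Q(t)-e^{it\Delta}v_+.\]
We must prove that $w\to0$ in $\hdot$. By \eqref{weak}, $\|v_+\|_{\hdot}+\|w\|_{\hdot}\lesssim\delta$ and
\begin{equation}\label{weak.w}
\tilde w(t)\rightharpoonup0,\qquad \la w(t),\Gamma(t)\varphi\ra_1=o(1)\quad(\varphi\in H^1).
\end{equation}

The three components of $u$ are thus asymptotically orthogonal in $\hdot$. The potential energy decouples as well. For $Q$ and $\eta$, this is the Brezis--Lieb lemma in the variable $y$. For $w$ and $e^{it\Delta}v_+$, it follows from the same lemma if $T_+<\infty$, and from $\|e^{it\Delta}v_+\|_{10/3}\to0$ if $T_+=\infty$. Now $E(Q)=E(W)+\frac12|\beta|^2\|W\|_2^2$, and $E(w)\approx\|w\|_{\hdot}^2$ because $w$ is small. By conservation of energy, there exists $\beta_\infty\ge0$ such that
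\begin{equation}\label{energy}
|\beta(t)|^2+2\|W\|_2^{-2}E(w(t))=\beta_\infty^2+o(1).
\end{equation}
If $\beta_\infty=0$, Theorem \ref{th.main} follows. From now on we assume $\beta_\infty>0$.

\subsection{A double Duhamel estimate}
Fix $t_0<T_+$. In this subsection, and in the proof of Theorem \ref{th.main} below, the frame before $t_0$ is replaced by its free continuation from $t_0$. For $t\ge t_0$ and $j\ge0$, let
\[
x_j^\pm(t)=\Big(2^{-j}\sup\Big\{\frac{\lambda(\sigma)}{\lambda(t)}:\ 0\le\pm(\sigma-t)\le4^j\lambda(t)^2,\ \sigma<T_+\Big\}\Big)^{1/2}.
\]
Since $\lambda'\in L^2$, the Cauchy--Schwarz inequality on dyadic time intervals shows that $(x_j^\pm)^2$ is bounded in $\ell^2$. That is,
\begin{equation}\label{l4}
\|x^\pm(t)\|_{\ell^4}\lesssim1.
\end{equation}

\begin{lemma}\label{lem.double}
Let $A\ge1$. For $t\ge t_0$ close to $T_+$,
\[
\|w(t)\|_{\hdot}^2\lesssim\min_\pm\|x^\pm(t)\|_{\ell^{4/3}(4^j\ge A)}+|\la\tilde w(t_0),\Theta(t)\ra_1|+\rho(t_0)+\nu(A)+o(1).
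\]
Here $\nu(A)\to0$ as $A\to\infty$, the function $\Theta$ is bounded in $\hdot$ independently of $A$, and $\Theta(t)\rightharpoonup0$ as $t\to T_+$. The term $o(1)$ depends on $A$ but is uniform in $t_0\le t$.
\end{lemma}

\begin{proof}
Let $\ell=A\lambda(t)^2$, so that $t+\ell<T_+$ for $t$ near $T_+$. Put
\[K_\pm=e^{-it\Delta}\Gamma(t)e^{\mp iA\Delta}W.\]
For the exact soliton $\Gamma^t(\cdot)W$, by \eqref{galilei}, the integrals $H([t-\ell,t])$ and $H([t,t+\ell])$ are equal to $\tilde Q(t)-K_-$ and $K_+-\tilde Q(t)$. For $Q$, the same equalities hold up to $o(1)$ in $\hdot$, because $m\in L^2(ds)$ implies that $\int|m|ds$ over $[t-\ell,t+\ell]$ tends to $0$. Similarly $\tilde Q(t_0)=H((-\infty,t_0])$ as a weak limit. Using \eqref{duhamel} on $[t_0,t]$ and on $[t,T_+)$, we obtain
\begin{align*}
\tilde w(t)+K_--\tilde w(t_0)&=H((-\infty,t-\ell])+O(\rho(t_0))+o(1),\\
\tilde w(t)+K_+&=-H([t+\ell,T_+))+O(\rho(t_0))+o(1).
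\end{align*}
We take the $\hdot$ inner product of these two identities, and set $\Theta=\tilde w+K_+$. By \eqref{weak} and \eqref{weak.w}, $\Theta\rightharpoonup0$ and $\la\tilde w,K_\pm\ra_1=o(1)$. Next,
\[\la K_-,K_+\ra_1=\la e^{2iA\Delta}(\nabla+i\beta)W,(\nabla+i\beta)W\ra,\]
which tends to $0$ as $A\to\infty$, uniformly for $|\beta|\le1$. Finally, by the dispersive estimate, the inner product of the two integrals is bounded by a constant times
\[
\iint_{\substack{\sigma\le t-\ell\\ t+\ell\le\sigma'<T_+}}\frac{(\lambda(\sigma)\lambda(\sigma'))^{1/2}}{(\sigma'-\sigma)^{5/2}}\,d\sigma\,d\sigma'\lesssim\sum_{4^j,4^l\ge A}2^{-\frac52|j-l|}\,x_j^-x_l^+.
\]
The lemma follows from H\"older's inequality and \eqref{l4}.
\end{proof}

\begin{lemma}\label{lem.seq}
There is a sequence $t_n\to T_+$ such that $\|w(t_n)\|_{\hdot}\to0$.
\end{lemma}

\begin{proof}
If $\lambda$ is bounded, choose $t_n\to T_+$ with $\lambda\le2\lambda(t_n)$ on $[t_n,T_+)$. Otherwise choose $t_n\to T_+$ with $\lambda\le\lambda(t_n)$ on $[0,t_n]$. In both cases $x_j^\pm(t_n)\lesssim2^{-j/2}$ for one of the two signs. In Lemma \ref{lem.double}, let $n\to\infty$, then $A\to\infty$, then $t_0\to T_+$.
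\end{proof}

\subsection{Slow variation of the scale of a travelling soliton}
To treat all times, we need to improve \eqref{l4} from $\ell^4$ to $\ell^{4/3}$ on one side.

\begin{lemma}\label{lem.mass}
There exist $\epsilon>0$, $t_*<T_+$ and $C>0$, depending on $u$, with the following property. Let $J\subset[t_*,T_+)$ be a compact interval on which $\|w\|_{\hdot}\le\epsilon$ and $\ell\le\lambda\le2\ell$. Assume that $\lambda$ takes the values $\ell$ and $2\ell$ at the endpoints of $J$. Then
\[\Big(\frac{\ell}{\sqrt{|J|}}\Big)^{2/3}\le C\int_Jk^2\,dt.\]
\end{lemma}

\begin{proof}
By scaling, take $\ell=1$. Let $J=[t',t'']$, $T=|J|$ and $\alpha^2=\int_Jk^2$. Then $\alpha\le1\le T$. We must show that $\alpha^{3/2}T^{1/4}\gtrsim1$. In this proof constants depend on $\beta_\infty$, and $o(1)$ is small when $t_*$ is close to $T_+$. By \eqref{energy}, $\beta_\infty/4\le|b|\le2\beta_\infty$ on $J$.

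Let $P$ be a Fourier multiplier with a smooth real symbol, equal to $1$ near $0$ and supported in the ball of radius $\beta_\infty/8$. Let $\Pi=1-P$. The Fourier transforms of $W$ and of the $Z_j$ are smooth away from the origin. Hence $PQ$ and $PG$ are Schwartz functions centered at $z(t)$, with seminorms $O(1)$ and $O(|m|)$.

On $J$, write $\eta=\eta_J+\Psi_J$, where $\Psi_J=-i\int_{t'}^te^{i(t-\sigma)\Delta}G\,d\sigma$. Then $\partial_t\eta_J=i\Delta\eta_J+iD$, and
\[\Psi_J(t)=w(t)-e^{i(t-t')\Delta}w(t')+O_{\hdot}(\rho(t')).\]
Consequently $\|\Psi_J\|_{\hdot}\lesssim\epsilon+o(1)$.

\medskip\noindent\emph{Step 1: a renormalized mass.}
Define
\begin{align*}
\MM&=\la\Pi u,u\ra-\la\Pi\eta_J,\eta_J\ra+\la PQ,Q+2\eta\ra\\
&=\lambda^2\|W\|_2^2+2\la Q,\eta\ra+\la\Pi\Psi_J,\Psi_J+2\eta_J\ra.
\end{align*}
The form $\la\Pi\cdot,\cdot\ra$ is bounded on $\hdot$. The function $e^{i\beta\cdot y}W$ depends continuously on $\beta\ne0$ in $\dot H^{-1}$, so $\la Q,\eta\ra=o(1)$ by \eqref{weak}. Thus $\MM=\lambda^2\|W\|_2^2+O(\epsilon)+o(1)$. For small $\epsilon$ and late $t_*$,
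\begin{equation}\label{jump}
|\MM(t'')-\MM(t')|\ge\|W\|_2^2.
\end{equation}
Differentiate the first expression of $\MM$, using \eqref{eq.eta} and $\la u,iF(u)\ra=0$:
\[\MM'=-2\la P\eta+\Pi\eta_J,iD\ra+2\la iPG,\eta\ra.\]
We have $P\eta+\Pi\eta_J=\eta-\Pi\Psi_J$. The identity $\re(f\,\overline{iF(f)})=0$ and its linearization at $Q$ give $\la\eta,iD\ra=-\la Q,i\NN\ra$. Therefore
\begin{equation}\label{Mprime}
\MM'=2\la Q,i\NN\ra+2\la\Pi\Psi_J,iD\ra+2\la iPG,\eta\ra.
\end{equation}

\medskip\noindent\emph{Step 2: estimate of the three terms.}
The last term is $O(k^2)$, and $\alpha^2\le\alpha^{3/2}T^{1/4}$. For the other two, let $R=(T^{1/2}/\alpha)^{1/3}\ge1$. (If $\alpha=0$, then $\lambda$ is constant on $J$, which is excluded.) Split $W=\varphi_1+\varphi_2$, with $\varphi_1=\chi(y/R)W$ and $\chi$ a cut-off function. Then
\begin{gather*}
\|\varphi_1\|_{20/13}\lesssim R^{1/4},\qquad\|\ZZ\varphi_1\|_{10/7}\lesssim R^{3/2},\\
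\|\nabla\varphi_2\|_2+\|\Delta\varphi_2\|_{10/7}\lesssim R^{-3/2}.
\end{gather*}
In $\Psi_J$, use the analogue of \eqref{form1} for $\varphi_1$ and that of \eqref{form2} for $\varphi_2$. The endpoint Strichartz estimate applies to the integrals. The boundary terms are bounded in $L^{10/3}$ by \eqref{galilei} and the Sobolev inequality. This gives
\[\|\Psi_J\|_{L^2(J;L^{10/3})}\lesssim R^{3/2}\alpha+R^{-3/2}T^{1/2}\lesssim\alpha^{1/2}T^{1/4}.\]
Since $\nabla\Delta^{-1}\Pi$ is bounded on $L^{10/3}$,
\[\int_J|\la\Pi\Psi_J,iD\ra|\,dt\lesssim\int_J\|\Psi_J\|_{10/3}\|\nabla D\|_{10/7}\,dt\lesssim\alpha^{3/2}T^{1/4}.\]

Next, $|\NN|\lesssim|Q|^{1/3}|\eta|^2+|\eta|^{7/3}$, so that
\begin{align*}
\int_J|\la\Gamma\varphi_1,i\NN\ra|\,dt&\lesssim\int_J\big(\|\eta\|_{20/3}^2+R^{1/4}\|\eta\|_{20/3}^{7/3}\big)dt\\
&\lesssim\alpha^{3/2}T^{1/4}+\alpha^{5/3}T^{1/6}\lesssim\alpha^{3/2}T^{1/4}.
\end{align*}
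For $\varphi_2$ we use the oscillation, through $i|b|^2\Gamma\varphi_2=b\cdot(\nabla\Gamma\varphi_2-\lambda^{-1}\Gamma\nabla\varphi_2)$. Integrating by parts and using $\|\NN\|_2\lesssim\|\nabla\NN\|_{10/7}$, we get $|\la\Gamma\varphi_2,i\NN\ra|\lesssim R^{-3/2}k$. Its integral over $J$ is $O(\alpha^{3/2}T^{1/4})$. The lemma now follows from \eqref{jump} and \eqref{Mprime}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{th.main}]
Take $t_0=t_n$ from Lemma \ref{lem.seq}, with $n$ large. Let $[t_0,t^*)$ be the largest interval on which $\|w\|_{\hdot}\le\epsilon$, and let $t\in[t_0,t^*)$.

For $l\ge1$, let $\sigma_l$ be the last time in $[t_0,t]$ at which $\lambda=2^l\lambda(t)$, if there is one. Let $\sigma_l'$ be the first time after $\sigma_l$ at which $\lambda=2^{l-1}\lambda(t)$. The intervals $J_l=[\sigma_l,\sigma_l']$ have disjoint interiors and satisfy the assumptions of Lemma \ref{lem.mass}. With $T_l=(t-\sigma_l)/\lambda(t)^2\ge|J_l|/\lambda(t)^2$, we have
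\[(x_j^-)^2\lesssim2^{-j}\Big(1+\sum_{l:\,T_l\le4^j}2^l\Big).\]
Therefore
\[
\sum_{4^j\ge A}(x_j^-)^{4/3}\lesssim A^{-1/3}+\sum_l\Big(\frac{2^l}{\sqrt{T_l}}\Big)^{2/3}\lesssim A^{-1/3}+\rho(t_0)^2.
\]
By Lemma \ref{lem.double}, for every fixed $A$,
\[\limsup_{n\to\infty}\ \sup_{t_n\le t<t^*}\|w(t)\|_{\hdot}^2\lesssim A^{-1/4}+\nu(A).\]
As $A$ is arbitrary, the left-hand side is zero. By continuity, $t^*=T_+$ for large $n$, and $w(t)\to0$ in $\hdot$. Finally $|\beta|\to\beta_\infty$ by \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.above}]
We use two results on solutions of \eqref{CP} with $\|\nabla u_0\|_2<\|\nabla W\|_2$. If $E(u_0)<E(W)$, then $u$ is global and $\|u\|_{S(\RR)}<\infty$ \cite{KV}. If $E(u_0)=E(W)$, then $u$ is global and has finite $S$ norm on at least one half-line \cite{SZ1}.

By Theorem \ref{th.main}, it suffices to show that, for small $\delta_1$, a solution as in the statement which does not scatter satisfies $\dist(u(t),\WW)\le\delta_0$ for $t$ near $T_+$. If this is false, time translation gives solutions $u_n$, with data $f_n$, such that
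\begin{gather*}
\limsup_nE(f_n)\le E(W),\qquad\limsup_n\|\nabla f_n\|_2\le\|\nabla W\|_2,\\
\dist(f_n,\WW)>\delta_0,
\end{gather*}
and whose $S$ norms are at least $n$ in both time directions.

We argue as in \cite[Subsection 2.2]{DM}, with the non-radial profile decomposition and the perturbation theory of \cite{KV}. The energies and the kinetic energies of the profiles and of the remainder decouple. By the Sobolev inequality, the energy of each piece is comparable to its kinetic energy. If all the profiles had energy less than $E(W)$, their kinetic energies would be less than that of $W$. The nonlinear profiles would then scatter, and $\|u_n\|_{S(\RR)}$ would be bounded.

Hence there is a single profile, with energy $E(W)$, and the remainder tends to $0$ in $\hdot$. Its time parameters are bounded, since otherwise $u_n$ would have small $S$ norm in one direction. Thus, up to phase, scaling, translation and extraction, $f_n\to f$ in $\hdot$, with $E(f)=E(W)$ and $\|\nabla f\|_2\le\|\nabla W\|_2$. By stability, the solution with data $f$ has infinite $S$ norm in both directions. By \cite{SZ1}, $\|\nabla f\|_2=\|\nabla W\|_2$. So $f$ is an extremizer of the Sobolev inequality and $f\in\WW$, a contradiction.
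\end{proof}

\section{Appendix}

\subsection{Proofs of the modulation and nonlinear estimates}\label{app.mod}

\begin{proof}[Proof of Lemma \ref{lem.mod}]
The expressions $\la\Gamma^{-1}f-W,Y_j\ra$ are smooth in the parameters, because $\Gamma$ can be moved onto $Y_j$. At $f=W$ and $\Gamma=\mathrm{Id}$ their Jacobian is invertible, since the derivatives of $\Gamma^{-1}W$ are the $\pm iZ_k$. The implicit function theorem and the symmetries give locally unique parameters, within $O(\delta)$ of those of a point of $\WW$ close to $u(t)$. They are $C^1$ in $t$, since $u$ is $C^1$ with values in $\dot H^{-1}$.

As $W$ and $|y|\nabla W$ are in $L^2$, we have $\|e^{i\beta\cdot y}W-W\|_{\hdot}\lesssim|\beta|$. Hence $\|\eta\|_{\hdot}\lesssim\delta$, and $\|\eps\|_\HH\lesssim\delta$ by \eqref{local}. By \eqref{frame},
\[\partial_s\eps=i\big(\Delta\eps+F(W+\eps)-F(W)\big)-i\,m\cdot\ZZ(W+\eps).\]
Testing against $Y_j$ gives $m=m^0(\eps)+O(\delta\|\eps\|_\HH+\delta|m|)$.
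\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.N}]
By scaling, take $\lambda=1$. We have
\[\nabla\NN=\big(F'(u)-F'(Q)\big)\nabla\eta+\big(F'(u)-F'(Q)-F''(Q)\eta\big)\nabla Q.\]
Since $F''$ is H\"older continuous of order $1/3$ and $|\nabla Q|\lesssim|\beta|W+\la y\ra^{-4}$,
\[
|\nabla\NN|\lesssim|\eta|^{4/3}\big(|\nabla\eta|+|\beta|W\big)+W^{7/6}|\eps|^{1/6}\big(|\nabla\eps|+|\eps|\big)+|\eps|^{4/3}\la y\ra^{-4}.
\]
Here we used $W^{1/3}\min(|\eps|,W)\le W^{7/6}|\eps|^{1/6}$. In $L^{10/7}$, the three terms are bounded respectively by constants times
\[
\delta\|\eta\|_{20/3}^{4/3},\qquad\|\la y\ra^{-5/6}\|_{20/3}\|\eps\|_{10/3}^{1/6}\|\eps\|_\HH,\qquad\|\la y\ra^{-4/3}\|_{10}\|\eps\|_{10/3}^{1/3}\|\eps\|_\HH.
\]
This proves the bound on $\NN$. The other bounds follow from \eqref{local} and Lemma \ref{lem.mod}.
\end{proof}

\subsection{Absence of embedded eigenvalues and resonances}\label{app.spec}
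We prove Lemma \ref{lem.spec}. Positivity arguments for the radial differential equations were used for the same purpose by Li and Yang \cite{LY}, for the cubic equation in dimension three.

Project on a real spherical harmonic of degree $\ell$. We keep the notation $a,c$ for the radial factors, and put $(w_1,w_2)=r^2(a,c)$. Then
\[
w_1''=(U-\tau)w_1-V_2w_2,\qquad w_2''=(U+\tau)w_2-V_2w_1,
\]
where $U=(\ell+1)(\ell+2)r^{-2}-V_1$.

\medskip\noindent\emph{Step 1: exponential decay.}
The functions $U$ and $V_2$ are integrable at infinity. By Levinson's theorem \cite[Chapter 3]{CL}, there is a basis of solutions asymptotic, with their derivatives, to $e^{\pm i\sqrt\tau r}(1,0)$ and $e^{\pm\sqrt\tau r}(0,1)$. The growing solution is excluded because $c\in\HH$.

The source $r^2(V_1a+V_2c)$ belongs to $\la r\ra^{-4/3}L^2(dr)\subset L^1(dr)$. The formula for the outgoing Green function thus gives $w_1=Ae^{i\sqrt\tau r}+o(1)$ for some constant $A$. The quantity $\im(\bar w_1w_1'+\bar w_2w_2')$ is constant. It vanishes at $0$ and tends to $\sqrt\tau|A|^2$ at infinity. Hence $A=0$.

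Therefore, if $(a,c)\ne0$, we can assume that it is real and that $(w_1,w_2)=e^{-\sqrt\tau r}(o(1),1+o(1))$. The functions $f=a+c$ and $g=a-c$ then decay exponentially and satisfy
\[L_+f=\tau g,\qquad L_-g=\tau f,\qquad f>0>g\ \text{ for large }r.\]

\medskip\noindent\emph{Step 2: the case $\ell\ge1$.}
Let $(r_0,\infty)$ be the largest interval on which $f>0>g$. If $r_0=0$ or $f(r_0)=0$, then $\tilde f=f\mathbf 1_{r>r_0}$ defines a function of $H^1$, and
\[\la L_+\tilde f,\tilde f\ra=\tau\int_{r>r_0}fg<0.\]
This contradicts $L_+\ge0$. Otherwise $g(r_0)=0$, and the same argument contradicts $L_-\ge0$.

\medskip\noindent\emph{Step 3: the case $\ell=0$.}
Test the equation for $f$ against $\Lambda g$, test the equation for $g$ against $\Lambda f$, and add. We use that $\la g,\Lambda g\ra=-\|g\|_2^2$, that $\Lambda$ is antisymmetric on $\hdot$, and that
\[-\int V(f\Lambda g+g\Lambda f)=\int(2V+y\cdot\nabla V)fg=\frac43\int V\,\frac{\Lambda W}W\,fg.\]
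The result is
\[\tau\big(\|f\|_2^2+\|g\|_2^2\big)=\frac43\int VWf\;y\cdot\nabla\Big(\frac gW\Big)dy.\]
Let $q=r^4W^2(g/W)'$. Then $q'=-r^4WL_-g=-\tau r^4Wf$, and $q=O(r^5)$ at the origin. Since $VW^{-2}=1+r^2/15$, we obtain
\begin{align*}
\tau^2\big(\|f\|_2^2+\|g\|_2^2\big)&=-\frac43|S^4|\int_0^\infty\Big(\frac1{r^3}+\frac1{15r}\Big)qq'\,dr\\
&=-\frac23|S^4|\int_0^\infty\Big(\frac3{r^4}+\frac1{15r^2}\Big)q^2\,dr\le0.
\end{align*}
Hence $f=g=0$, a contradiction. The lemma is proved. \qed

\end{document}
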